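\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=3cm]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Aut}{Aut}

\begin{document}

\title{The degree growth of a rational map}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the degrees of the iterates of a dominant rational map exceed their exponential growth rate by at most a polynomial factor, and we find the optimal exponent. In particular, no birational map has intermediate degree growth.
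The proof uses the Hodge index theorem to obtain an inequality modelled on the Toda lattice.
The same method, combined with the N\'eron-Severi Lie algebra, bounds the nilpotency class of unipotent groups acting on the cohomology of a compact K\"ahler manifold. This proves a conjecture of Dinh, Lin, Oguiso and Zhang.
\end{abstract}

\section*{Introduction}

Let $X$ be a normal projective variety of dimension $n\geq 2$ over an algebraically closed field, $\omega$ an ample class and $\varphi:X\dashrightarrow X$ a dominant rational map. We also allow $X$ to be a compact K\"ahler manifold, with $\omega$ K\"ahler and $\varphi$ meromorphic.
The $p$-th degree of $\varphi$ is the intersection number $\deg_p(\varphi)=(\varphi^*\omega)^p\,\omega^{n-p}$, computed on the graph.
Degrees are submultiplicative up to a constant \cite{DS,Tr,Da}. Hence the \emph{dynamical degrees}
$$\lambda_p=\lim_{m\to\infty}\deg_p(\varphi^m)^{1/m}$$
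exist, and $\deg_p(\varphi^m)\geq c\,\lambda_p^m$ for some $c>0$. In the other direction the definition only gives $\deg_p(\varphi^m)\leq \lambda_p^m e^{o(m)}$.

The subexponential factor is understood in several cases. For a birational map of a surface with $\lambda_1=1$ it is bounded, linear or quadratic \cite{Gi,DiF}, and for monomial maps it is polynomial \cite{FW}. If $\lambda_1^2>\lambda_2$, then $\deg_1(\varphi^m)/\lambda_1^m$ converges. This was proved by Boucksom, Favre and Jonsson for surfaces \cite{BFJ}, and by Dang and Favre in any dimension in characteristic zero \cite{DaF}. For automorphisms of compact K\"ahler manifolds with $\lambda_1=1$, Dinh, Lin, Oguiso and Zhang proved that $\deg_1(\varphi^m)=O(m^{2(n-1)})$ \cite{DLOZ}.

For a general rational map the degrees are not governed by the powers of one matrix. Silverman conjectured, for maps of projective space, that $\deg_1(\varphi^m)/\lambda_1^m$ is nevertheless polynomially bounded, and moreover that the best exponent is an integer at most $n$ \cite{Si}. Urech asked whether a birational map can have intermediate degree growth, such as $e^{\sqrt m}$ \cite{Ur}. We know of no earlier answer to the question of polynomial boundedness, even in dimension three. (Our account of the literature on degree growth goes up to 2025.)

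In \S3 we answer this question for all $p$ and in every characteristic. Theorem \ref{uniform} states that
$$\deg_p(\varphi^m)\leq C\,m^{2p(n-p)}\lambda_p^m\qquad (m\geq1),$$
with an explicit constant $C$. Theorem \ref{blocks} lowers the exponent to $2(p-a)(b-p)$, where $[a,b]$ is the edge of the concave polygon $p\mapsto\log\lambda_p$ containing $p$. At a vertex of the polygon, $\deg_p(\varphi^m)/\lambda_p^m$ converges exponentially fast. All these exponents are attained. Thus intermediate growth does not occur, and Silverman's exponent is finite. We do not prove that it is an integer.

The method is related to the theory of Lefschetz modules of Looijenga and Lunts \cite{LL}, in the form in which Patimo applied it to Soergel modules \cite{Pa}. Two ideas from there are relevant. The first is that a class on the boundary of the ample cone has a weight filtration whose graded pieces are again polarized. For modules of length two this amounts to the Hodge index theorem, which we apply in \S1 and \S2 to obtain an estimate for cross ratios of intersection numbers. For the degrees $d_p(m)=\deg_p(\varphi^m)$ it reads
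$$\left|\log\frac{d_p(m+1)\,d_p(m-1)}{d_p(m)^2}\right|\leq C\,\frac{\sqrt{d_{p-1}(m)\,d_{p+1}(m)}}{d_p(m)}.$$
This is an inequality form of the Toda equations for $\sqrt{d_p}$, and a maximum principle turns it into the bounds above. The closest earlier argument is that of Xie \cite{Xi}, who used Siu's inequality to derive recursive inequalities for mixed degrees and to compute dynamical degrees.

The second idea is that a polarization makes the N\'eron-Severi Lie algebra stable under adjoints. We use it to enlarge the K\"ahler cone of a compact K\"ahler manifold to a convex cone preserved by every unipotent automorphism of the algebra $\bigoplus_pH^{p,p}(X,\R)$. In \S4 we show that a unipotent group preserving this cone has nilpotency class at most $n-1$. For groups of automorphisms of $X$ with zero entropy this is the conjecture of \cite{DLOZ}. In the Appendix we deduce the optimal growth bound on each $H^{p,q}(X)$.

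\subsection*{Notation}

Products of $n$ classes of degree two denote intersection numbers. For a sequence $w$ we put $\Delta^2w(m)=w(m+1)-2w(m)+w(m-1)$. A real symmetric bilinear form is called \emph{hyperbolic} if it is not positive definite on any plane. It is allowed to be degenerate.

\section{Lefschetz modules}

We follow \cite{LL} and \cite[\S1]{Pa}. Let $M=\bigoplus_kM_k$ be a finite dimensional graded real vector space whose degrees all have the parity of $n$, and let $h$ act on $M_k$ by $k$. Fix a non-degenerate $(-1)^n$-symmetric form $Q$ which pairs $M_k$ with $M_{-k}$. Let $V$ be a vector space of commuting operators $e_x$ of degree $2$, all skew with respect to $Q$.

An element $\omega\in V$ is \emph{Lefschetz} if $e_\omega^k:M_{-k}\to M_k$ is bijective for all $k>0$. There is then a unique operator $f_\omega$ of degree $-2$ with $[e_\omega,f_\omega]=h$. Moreover $M$ is the direct sum of the spaces $e_\omega^jP_{-k}$ for $0\leq j\leq k$, where $P_{-k}$ is the kernel of $e_\omega^{k+1}$ on $M_{-k}$.

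\begin{definition}
The \emph{N\'eron-Severi Lie algebra} $\mathfrak g(V,M)$ is generated by the operators $e_x$ and $f_\omega$. A Lefschetz element $\omega$ is a \emph{polarization} if $Q(a,e_\omega^ka)>0$ for all $k\geq0$ and all non-zero $a\in P_{-k}$.
\end{definition}

\subsection{The cone of polarizations}

The following lemma is the positivity behind the semisimplicity of $\mathfrak g(V,M)$ proved in \cite{LL,Pa}.

\begin{lemma}\label{adjoint}
Let $\omega$ be a polarization, and put $e=e_\omega$ and $f=f_\omega$. There is a Euclidean inner product on $M$, determined by $Q$, $h$ and $e$, for which the adjoint of $e_x$ is
$$e_x^*=-\tfrac12[f,[f,e_x]]\in\mathfrak g(V,M)\qquad\text{for all }x\in V.$$
\end{lemma}

\begin{proof}
Let $\sigma=\exp(e)\exp(-f)\exp(e)$ and $(a,b)=Q(a,\sigma b)$. For $a\in P_{-k}$ we have $\sigma(e^ja/j!)=(-1)^je^{k-j}a/(k-j)!$. Since $e$ is skew, the spaces $e^jP_{-k}$ are mutually orthogonal for $(\cdot,\cdot)$, and
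$$(e^ja,e^jb)=\frac{j!}{(k-j)!}\,Q(a,e^kb)\qquad(a,b\in P_{-k}).$$
So $(\cdot,\cdot)$ is symmetric and positive definite. As $e_x$ is skew for $Q$, we have $e_x^*=-\sigma^{-1}e_x\sigma$.

The operator $e_x$ commutes with $e$ and has weight $2$. Hence there is a map of $\mathfrak{sl}_2$-modules $\mathfrak{sl}_2\to\mathfrak{gl}(M)$ sending $e$ to $e_x$. We conclude by applying it to the identity $\sigma^{-1}e\sigma=-f=\frac12[f,[f,e]]$.
\end{proof}

\begin{prop}\label{convex}
Every connected component $\cP$ of the set of polarizations is an open convex cone in $V$.
\end{prop}

\begin{proof}
Fix bases of the spaces $M_k$ and consider the homogeneous polynomial
$$\Phi(\omega)=\prod_{k>0}\det\left(e_\omega^k:M_{-k}\to M_k\right)^k.$$
On the set $\{\Phi\neq0\}$ the spaces $P_{-k}$ vary continuously and the forms $Q(a,e_\omega^kb)$ on them are non-degenerate. So $\cP$ is a connected component of this set, and it is an open cone.

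Let $\omega\in\cP$ and $x\in V$. Put $e=e_\omega$, $f=f_\omega$ and $Y=\frac12[e_x,f]$. Then $Y$ is an element of $\mathfrak g(V,M)$ of degree zero, and $[Y,e]=e_x$. Thus the derivative of $e_\omega^k$ in the direction $x$ is $[Y,e^k]$, which gives
$$\partial_x\log|\Phi|=\sum_{k>0}k\left(\tr Y|_{M_k}-\tr Y|_{M_{-k}}\right)=\tr(hY)=\tr(e_xf).$$
Differentiating $[e_\omega,f_\omega]=h$ shows that $\partial_xf_\omega-[Y,f]$ commutes with $e$. It has degree $-2$, so it vanishes. By Lemma \ref{adjoint} we get $\partial_xf_\omega=[Y,f]=-e_x^*$, and therefore
$$\partial_x^2\log|\Phi|=-\tr(e_xe_x^*)\leq0.$$

Hence $|\Phi|\geq\min(|\Phi(\alpha)|,|\Phi(\beta)|)$ on any segment $[\alpha,\beta]$ contained in $\cP$. For fixed $\alpha\in\cP$, it follows that the set of $\beta\in\cP$ with $[\alpha,\beta]\subseteq\cP$ is closed in $\cP$. It is also open and non-empty, so it equals $\cP$.
\end{proof}

\begin{remark}
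Proposition \ref{convex} is due to Kashiwara and Kawai \cite[Proposition 1.2.2]{KK}; see also \cite{AHL}.
\end{remark}

\subsection{The weight filtration of an isotropic class}

A form $q$ of signature $(1,r)$ on $V$ makes $\R\oplus V\oplus\R$ into a Lefschetz module, polarized by the classes $\omega$ with $q(\omega,\omega)>0$. An isotropic class $L\neq0$ is not Lefschetz. Its weight filtration induces on $V$ the flag $\R L\subset L^\perp\subset V$, and the graded piece $L^\perp/\R L$ is polarized by $-q$. The triangle inequality in this piece has the following consequence.

\begin{lemma}\label{ptolemy}
Let $q$ be a hyperbolic form on $V$, and let $x_1,\dots,x_4\in V$ be such that all the numbers $q_{ij}=q(x_i,x_j)$ are positive. Then each of
$$\sqrt{q_{12}q_{34}},\qquad\sqrt{q_{13}q_{24}},\qquad\sqrt{q_{14}q_{23}}$$
is at most the sum of the other two.
\end{lemma}

\begin{proof}
Add to $V$ four orthogonal vectors $\epsilon_i$ of square $-1$, and replace $x_i$ by $x_i+\sqrt{q_{ii}}\,\epsilon_i$. The form remains hyperbolic, the $q_{ij}$ with $i\neq j$ do not change, and the $x_i$ become isotropic.

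Put $L=x_4$. We claim that $q\leq0$ on $L^\perp$. Otherwise take $y\in L^\perp$ with $q(y,y)>0$. Then $q\leq0$ on $y^\perp$, so the isotropic vector $L\in y^\perp$ is orthogonal to $y^\perp$. It is therefore orthogonal to all of $V$, contradicting $q_{14}>0$.

For $i\leq3$ let $y_i=x_i/q_{i4}$. For $i\neq j$ we have $y_i-y_j\in L^\perp$ and
$$-q(y_i-y_j,y_i-y_j)=\frac{2q_{ij}}{q_{i4}q_{j4}}.$$
Apply the triangle inequality for the seminorm $\sqrt{-q}$ on $L^\perp$, and multiply by $\sqrt{q_{14}q_{24}q_{34}/2}$.
\end{proof}

\begin{remark}
Lemma \ref{ptolemy} is a form of Ptolemy's inequality and is not new. For its role in the theory of Lorentzian polynomials see \cite{BHKL}.
\end{remark}

\section{Application to intersection numbers}

\begin{definition}
A \emph{positive system} of degree $n$ is a real vector space $V$ with a symmetric $n$-linear form, written as a product, and a subset $\cN\subseteq V$ such that:
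\begin{enumerate}[i)]
\item every product of $n$ elements of $\cN$ is positive;
\item for every product $\Theta$ of $n-2$ elements of $\cN$, the form $q_\Theta(x,y)=xy\Theta$ is hyperbolic.
\end{enumerate}
Two elements $\alpha,\beta\in\cN$ are \emph{$K$-close} if $K^{-1}\beta\Theta\leq\alpha\Theta\leq K\beta\Theta$ for every product $\Theta$ of $n-1$ elements of $\cN$.
\end{definition}

We fix a positive system. The next lemma is a numerical substitute for Siu's inequality; compare \cite{HX}.

\begin{lemma}\label{siu}
If $\alpha,\beta\in\cN$ and $\Theta$ is a product of $n-1$ elements of $\cN$, then
$$\frac{\alpha\Theta}{\beta\Theta}\leq4^{n-1}\,\frac{\alpha\beta^{n-1}}{\beta^n}.$$
\end{lemma}

\begin{proof}
Write $\Theta=\gamma\Theta'$ and $q=q_{\Theta'}$. Lemma \ref{ptolemy}, applied to $\alpha,\gamma,\beta,\beta$, gives
$$\frac{q(\alpha,\gamma)}{q(\beta,\gamma)}\leq4\,\frac{q(\alpha,\beta)}{q(\beta,\beta)}.$$
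So we may replace the factors of $\Theta$ by $\beta$ one at a time, losing a factor $4$ at each step.
\end{proof}

\begin{prop}\label{cross}
Suppose that $\beta,\beta'$ are $K$-close and that $\omega,\omega'$ are $K$-close. Put $d_j=\beta^j\omega^{n-j}$. Then for $0<p<n$
$$\left|\log\frac{(\beta^p\omega^{n-p})\,(\beta'^{\,p}\omega'^{\,n-p})}{(\beta'^{\,p}\omega^{n-p})\,(\beta^p\omega'^{\,n-p})}\right|\leq2p(n-p)K^{2n}\,\frac{\sqrt{d_{p-1}d_{p+1}}}{d_p}.$$
\end{prop}

\begin{proof}
For $0\leq i\leq p$ and $0\leq j\leq n-p$ let $G(i,j)=\beta'^{\,i}\beta^{p-i}\omega'^{\,j}\omega^{n-p-j}$. For $i<p$ and $j<n-p$ put
$$A_{ij}=\sqrt{G(i,j)\,G(i+1,j+1)},\qquad B_{ij}=\sqrt{G(i+1,j)\,G(i,j+1)}.$$
The logarithm in the statement is the telescoping sum $2\sum_{i,j}\log(A_{ij}/B_{ij})$, which has $p(n-p)$ terms.

Fix $i$ and $j$, and let $q=q_\Theta$ with $\Theta=\beta'^{\,i}\beta^{p-1-i}\omega'^{\,j}\omega^{n-p-1-j}$. Then $A_{ij}^2=q(\beta,\omega)q(\beta',\omega')$ and $B_{ij}^2=q(\beta',\omega)q(\beta,\omega')$. By Lemma \ref{ptolemy} and closeness,
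$$|A_{ij}-B_{ij}|\leq\sqrt{q(\beta,\beta')\,q(\omega,\omega')}\leq K^n\sqrt{d_{p+1}d_{p-1}}.$$
Closeness also gives $A_{ij},B_{ij}\geq K^{-n}d_p$. We conclude because $|\log(A/B)|\leq|A-B|/\min(A,B)$ for $A,B>0$.
\end{proof}

\section{The degrees of a rational map}

Let $X$, $\omega$ and $\varphi$ be as in the Introduction, and write $d_p(m)=\deg_p(\varphi^m)$.

\subsection{Basic properties of the degrees}

Let $X_N\subseteq X^{N+1}$ be the closure of the graph of $(\varphi,\dots,\varphi^N)$. In the K\"ahler case we replace it by a K\"ahler resolution. For $0\leq i\leq N$ let $\omega_i$ be the pullback of $\omega$ by the $i$-th projection. By the projection formula, the numbers $\omega_{i_1}\cdots\omega_{i_n}$ do not depend on $N$. Forgetting the coordinate of index $0$ is a map of degree $\delta=\deg(\varphi)$, the degree of the field extension (the topological degree in the K\"ahler case). Hence
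\begin{equation}\label{shift}
\omega_{i_1+1}\cdots\omega_{i_n+1}=\delta\cdot\omega_{i_1}\cdots\omega_{i_n}.
\end{equation}
We have $d_p(m)=\omega_m^p\omega_0^{n-p}$, $\lambda_0=1$ and $\lambda_n=\delta$.

The set $\cN=\{\omega_0,\omega_1,\dots\}$ defines a positive system on the vector space that it freely generates. Indeed, the $\omega_i$ are nef and $\omega_i^n>0$, so their products are positive by the Khovanskii-Teissier inequality $(\gamma_1\cdots\gamma_n)^n\geq\prod_i\gamma_i^n$ \cite[\S1.6]{La}. Condition ii) is the Hodge index theorem for nef classes. For ample classes it follows by cutting $X_N$ down to an irreducible surface and resolving. For K\"ahler classes it is part of \cite{DN}. The nef case follows because hyperbolicity is a closed condition.

In particular $d_{p-1}(m)d_{p+1}(m)\leq d_p(m)^2$, so that
$$\theta_p:=\frac{\sqrt{\lambda_{p-1}\lambda_{p+1}}}{\lambda_p}\leq1\qquad(0<p<n).$$
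By Lemma \ref{siu} and \eqref{shift}, the classes $\omega_i$ and $\omega_{i+1}$ are $K$-close for every $i$, where
\begin{equation}\label{K}
K=4^{n-1}\max\left\{\frac{\deg_1(\varphi)}{\deg_0(\varphi)},\ \frac{\deg_{n-1}(\varphi)}{\deg_n(\varphi)}\right\}.
\end{equation}

\subsection{A Toda inequality}

We put
$$v_p(m)=\log\frac{d_p(m)}{\omega^n\,\lambda_p^m}.$$
Then $v_0=v_n=0$ and $v_p(0)=0$. By the definition of $\lambda_p$ we have $v_p(m)=o(m)$.

\begin{prop}\label{toda}
For $0<p<n$ and $m\geq1$,
$$|\Delta^2v_p(m)|\leq2p(n-p)K^{2n}\,\theta_p^m\,\exp\left(\frac{v_{p-1}(m)+v_{p+1}(m)}2-v_p(m)\right).$$
\end{prop}

\begin{proof}
Apply Proposition \ref{cross} to $\beta=\omega_m$, $\beta'=\omega_{m+1}$ and the pair $\omega_0,\omega_1$. By \eqref{shift},
$$\omega_{m+1}^p\omega_1^{n-p}=\delta\,d_p(m),\qquad\omega_m^p\omega_1^{n-p}=\delta\,d_p(m-1).$$
So the cross ratio is $d_p(m)^2/(d_p(m+1)d_p(m-1))$, whose logarithm is $-\Delta^2v_p(m)$.
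\end{proof}

We will combine this with an elementary lemma. It says that a sequence which is almost convex when it is large cannot rise quickly without growing linearly.

\begin{lemma}\label{ode}
Let $w(0),w(1),\dots$ be real numbers with $w(m)=o(m)$, and suppose that $\Delta^2w(m)\geq-Ce^{-w(m)}$ for all $m\geq1$, where $C>0$. Then
$$e^{w(m)/2}\leq e^{w(0)/2}+m\sqrt C.$$
\end{lemma}

\begin{proof}
It suffices to prove $e^{w(m)/2}-e^{w(m-1)/2}\leq\sqrt C$ when $\eta:=w(m)-w(m-1)$ is positive. We claim that
\begin{equation}\label{claim}
\frac\eta2\left(1-e^{-\eta/2}\right)<Ce^{-w(m)}.
\end{equation}
Assume the contrary, and put $\eta_k=w(m+k)-w(m+k-1)$. Let $k\geq0$ and suppose that $\eta_1,\dots,\eta_k\geq\eta/2$. Then $w(m+j)\geq w(m)+j\eta/2$ for $0\leq j\leq k$, whence
$$\eta_{k+1}\geq\eta-C\sum_{j=0}^ke^{-w(m+j)}\geq\eta-\frac{Ce^{-w(m)}}{1-e^{-\eta/2}}\geq\frac\eta2.$$
By induction all the $\eta_k$ are at least $\eta/2$. This contradicts $w(m)=o(m)$ and proves \eqref{claim}.

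Since $1-e^{-\eta/2}\leq\eta/2$, we obtain $(1-e^{-\eta/2})^2<Ce^{-w(m)}$. Therefore
$$e^{w(m)/2}-e^{w(m-1)/2}=e^{w(m)/2}\left(1-e^{-\eta/2}\right)<\sqrt C.\qedhere$$
\end{proof}

\subsection{The polynomial bound and consequences}

\begin{theorem}\label{uniform}
Let $\varphi$ be a dominant rational or meromorphic map as above, and let $K$ be given by \eqref{K}. For all $0\leq p\leq n$ and $m\geq0$,
$$\deg_p(\varphi^m)\leq\omega^n\left(1+\sqrt2\,K^nm\right)^{2p(n-p)}\lambda_p^m.$$
\end{theorem}

\begin{proof}
Put $c_p=p(n-p)$, so that $c_{p-1}+c_{p+1}-2c_p=-2$, and define
$$w(m)=\max_{0<p<n}\frac{v_p(m)}{c_p}.$$
Then $w(0)=0$ and $w(m)=o(m)$. Also $v_j\leq c_jw$ for all $0\leq j\leq n$.

Fix $m\geq1$ and choose $p$ with $v_p(m)=c_pw(m)$. For this $p$,
$$\frac{v_{p-1}(m)+v_{p+1}(m)}2-v_p(m)\leq-w(m).$$
Since $w(m\pm1)\geq v_p(m\pm1)/c_p$ and $\theta_p\leq1$, Proposition \ref{toda} yields
$$\Delta^2w(m)\geq\frac{\Delta^2v_p(m)}{c_p}\geq-2K^{2n}e^{-w(m)}.$$
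By Lemma \ref{ode} we have $e^{w(m)/2}\leq1+\sqrt2\,K^nm$. The theorem follows from $v_j\leq c_jw$.
\end{proof}

\begin{cor}\label{zero}
If the sequence $\deg_1(\varphi^m)$ grows subexponentially, then
$$\deg_p(\varphi^m)=O(m^{2p(n-p)})\qquad\text{for all }p.$$
In particular $\deg_1(\varphi^m)=O(m^{2(n-1)})$.
\end{cor}

\begin{proof}
We have $\lambda_1=1$, and log-concavity gives $\lambda_p\leq\lambda_1^p=1$.
\end{proof}

The exponent can be lowered when the dynamical degrees are not in geometric progression. We call an index $p$ a \emph{vertex} if $p\in\{0,n\}$ or $\lambda_p^2>\lambda_{p-1}\lambda_{p+1}$.

\begin{theorem}\label{blocks}
\begin{enumerate}[i)]
\item Let $0<p<n$ be a vertex. There is a constant $c>0$ such that, for every $\tau>\sqrt{\lambda_{p-1}\lambda_{p+1}}$,
$$\deg_p(\varphi^m)=c\,\lambda_p^m+O(\tau^m).$$
\item Let $a<b$ be consecutive vertices and let $a\leq p\leq b$. Then
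$$\deg_p(\varphi^m)=O\left(m^{2(p-a)(b-p)}\lambda_p^m\right).$$
\end{enumerate}
\end{theorem}

\begin{proof}
i) Let $\theta_p<\theta<1$. Since every $v_j$ is $o(m)$, Proposition \ref{toda} gives $\Delta^2v_p(m)=O(\theta^m)$. So the differences $v_p(m+1)-v_p(m)$ converge, with error $O(\theta^m)$. Their limit is zero because $v_p(m)=o(m)$. Summing once more, we see that $v_p(m)$ converges, again with error $O(\theta^m)$. It remains to exponentiate.

ii) By i) there is $B\geq0$ with $v_a,v_b\leq B$. This settles the cases $p=a$ and $p=b$, so we assume $b-a\geq2$. Put $c_p=(p-a)(b-p)$ and $w=\max_{a<p<b}v_p/c_p$. Then $v_j\leq c_jw+B$ for $a\leq j\leq b$, and again $c_{p-1}+c_{p+1}-2c_p=-2$. Choosing a maximizing index as in the proof of Theorem \ref{uniform}, we find
$$\Delta^2w(m)\geq-2n^2K^{2n}e^Be^{-w(m)}.$$
Lemma \ref{ode} gives $e^{w(m)}=O(m^2)$, and the claim follows.
\end{proof}

\begin{example}\label{torus}
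Let $X=E^n$ for an elliptic curve $E$, with the product polarization, and let $\varphi$ be given by an integer matrix $A$ with $\det A\neq0$. Up to a constant factor, $\deg_p(\varphi^m)$ is the square of the Hilbert-Schmidt norm of $\bigwedge^pA^m$.

Take for $A$ a direct sum of Jordan blocks with strictly decreasing positive integer eigenvalues. The vertices are then the partial sums of the sizes of the blocks. In the $j$-th exterior power of a Jordan block of size $r$, the largest Jordan block has size $j(r-j)+1$. Hence $\deg_p(\varphi^m)\asymp m^{2(p-a)(b-p)}\lambda_p^m$. So the exponents in Theorem \ref{blocks} are optimal for every set of vertices. A single unipotent block shows the same for Theorem \ref{uniform} and Corollary \ref{zero}.
\end{example}

\begin{remark}
The constant $K$ involves only the degrees of $\varphi$ itself. Thus Theorem \ref{uniform} turns the single number $\deg_p(\varphi^m)$ into an explicit lower bound for $\log\lambda_p$, with error $O((\log m)/m)$.
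\end{remark}

\section{Unipotent automorphisms of the cohomology}

From now on $X$ is a compact K\"ahler manifold of dimension $n\geq2$. Let $M=\bigoplus_pH^{p,p}(X,\R)$, with $H^{p,p}$ placed in degree $2p-n$, and put $Q(a,b)=(-1)^p\int_Xab$ for $a\in H^{p,p}$. The space $V=H^{1,1}(X,\R)$ acts by cup product, and K\"ahler classes are polarizations. We denote by $\cP$ the connected component of the set of polarizations that contains them.

By Proposition \ref{convex}, $\cP$ is an open convex cone. We may therefore use the mixed Hodge-Riemann relations of Cattani \cite{Ca}: if $\gamma_0,\dots,\gamma_k$ lie in an open convex cone of polarizations, then $Q(a,\gamma_1\cdots\gamma_ka)>0$ for all non-zero $a\in M_{-k}$ with $\gamma_0\cdots\gamma_ka=0$. The cases $k=n$ and $k=n-2$ show that $\cN=\cP$ defines a positive system on $V$.

We say that a subgroup of $GL(V)$ is \emph{admissible} if its elements are unipotent and preserve both $\cP$ and the intersection numbers.

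\subsection{Degree growth along a group}

\begin{prop}\label{group}
Let $\Gamma$ be an admissible group with a finite symmetric generating set $S$ and word length $|\cdot|$. For each $\omega\in\cP$ there is a constant $C$ such that
$$(g\omega)\,\omega^{n-1}\leq C\,|g|^{2(n-1)}\qquad\text{for all }g\in\Gamma\setminus\{1\}.$$
\end{prop}

\begin{proof}
By Kolchin's theorem $\Gamma$ is a group of unitriangular matrices. So $\|g\|$ is polynomially bounded in $|g|$, and $\Gamma$, being nilpotent, has polynomial growth. For an integer $t\geq1$, the series
$$\beta=\sum_{g\in\Gamma}e^{-|g|/t}\,g\omega$$
therefore converges to an element of $\cP$. Comparing coefficients shows that $g\beta$ and $\beta$ are $e^{|g|/t}$-close. By Lemma \ref{siu} there is $K$, independent of $t$, such that $\omega$ and $s\omega$ are $K$-close for all $s\in S$.

Put $d_j=\beta^j\omega^{n-j}$. For $0\leq j\leq n-1$ define
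$$a_j(g)=\frac{\beta^j\,(g\omega)\,\omega^{n-j-1}}{d_j},\qquad A_j=\max_{|g|\leq t}\sqrt{a_j(g)}.$$
We have $a_j(1)=1$. Since $a_{n-1}(g)=(g^{-1}\beta)^{n-1}\omega/d_{n-1}$, we also have $A_{n-1}\leq e^n$.

Let $j\leq n-2$, $g\in\Gamma$ and $s\in S$. Put $k=n-j-1$, $\alpha=g\omega$ and $\omega'=s^{-1}\omega$, and consider the ratios
$$r_i=\frac{\beta^j\alpha\,\omega'^{\,i}\omega^{k-i}}{\beta^{j+1}\omega'^{\,i}\omega^{k-i}}\qquad(0\leq i\leq k).$$
For $i<k$ let $q=q_\Theta$ with $\Theta=\beta^j\omega'^{\,i}\omega^{k-1-i}$. Then $r_i=q(\alpha,\omega)/q(\beta,\omega)$ and $r_{i+1}=q(\alpha,\omega')/q(\beta,\omega')$. By Lemma \ref{ptolemy} and closeness,
$$\left|\sqrt{r_{i+1}}-\sqrt{r_i}\right|\leq\sqrt{\frac{q(\alpha,\beta)\,q(\omega,\omega')}{q(\beta,\omega)\,q(\beta,\omega')}}\leq K^{2n}\sqrt{a_{j+1}(g)\,\frac{d_j}{d_{j+1}}}.$$
At the two ends we have
$$r_0=a_j(g)\,\frac{d_j}{d_{j+1}},\qquad r_k=\frac{(s\beta)^j(sg\omega)\,\omega^k}{(s\beta)^{j+1}\omega^k}\geq e^{-2n/t}\,a_j(sg)\,\frac{d_j}{d_{j+1}}.$$
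Summing over $i$ gives
$$\sqrt{a_j(sg)}\leq e^{n/t}\left(\sqrt{a_j(g)}+nK^{2n}\sqrt{a_{j+1}(g)}\right).$$
Iterating along a word of length at most $t$, we obtain $A_j\leq e^n(1+tnK^{2n}A_{j+1})$. By descending induction on $j$ it follows that $A_0=O(t^{n-1})$. Since $a_0(g)=(g\omega)\omega^{n-1}/\omega^n$, we conclude by taking $t=|g|$.
\end{proof}

\subsection{The nilpotency class}

\begin{theorem}\label{class}
Every admissible group is nilpotent of class at most $n-1$.
\end{theorem}

\begin{proof}
The group is nilpotent by Kolchin's theorem. Let $c\geq1$ be its class. Choose $g_1,\dots,g_c$ whose iterated commutator $z$ is not $1$, and let $\Gamma$ be the group they generate. Commutators of length $c$ are multiplicative in each entry, so $z^{m^c}$ is the iterated commutator of $g_1^m,\dots,g_c^m$. Hence $|z^{m^c}|=O(m)$.

Let $D=\log z$. As $\cP$ is open, we can choose $\omega\in\cP$ with $D\omega\neq0$. The function $F(s)=(e^{sD}\omega)\,\omega^{n-1}$ is a polynomial in $s$. The polynomial $(e^{sD}\omega)^n$ is constant on $\Z$, hence constant. Differentiating it twice at $0$ gives
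$$(D\omega)\,\omega^{n-1}=0,\qquad F''(0)=(D^2\omega)\,\omega^{n-1}=-(n-1)(D\omega)^2\omega^{n-2}.$$
The last number is positive, because $\omega$ is a polarization and $D\omega$ is a non-zero primitive class. So $F$ has degree at least $2$. On the other hand $F(m^c)=O(m^{2(n-1)})$ by Proposition \ref{group}. It follows that $2c\leq2(n-1)$.
\end{proof}

A subgroup of $\Aut(X)$ whose elements have zero entropy has a subgroup of finite index acting unipotently on $H^2(X,\R)$. The class of the image of this subgroup in $GL(H^2(X,\R))$ is called the \emph{essential nilpotency class} in \cite{DLOZ}, where it is conjectured to be at most $n-1$.

\begin{cor}\label{dloz}
Let $G\subseteq\Aut(X)$ act unipotently on $H^2(X,\R)$. Then the image of $G$ in $GL(H^2(X,\R))$ has nilpotency class at most $n-1$ and derived length at most $\lceil\log_2n\rceil$.
\end{cor}

\begin{proof}
The group $G$ permutes the components of the set of polarizations and preserves the K\"ahler cone. So its image in $GL(V)$ is admissible. An element acting trivially on $V$ fixes a K\"ahler class $\omega$, and hence preserves the positive Hermitian form $\int_X\xi\bar\xi\,\omega^{n-2}$ on $H^{2,0}(X)$. Being unipotent, it acts trivially on $H^2(X,\R)$. Now Theorem \ref{class} applies. Finally, a nilpotent group of class $c$ has derived length at most $\lceil\log_2(c+1)\rceil$.
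\end{proof}

\begin{example}
The integral unitriangular group of size $n$ acts on $E^n$, faithfully on $H^2$. Its class is $n-1$ and its derived length is $\lceil\log_2n\rceil$. So both bounds are optimal. The bound on the derived length proved in \cite{DLOZ} is $n-1$.
\end{example}

The cone $\cP$, unlike the K\"ahler cone, is also preserved by symmetries of the cohomology that do not come from $X$. This allows us to drop the assumption on the entropy.

\begin{cor}\label{algebra}
\begin{enumerate}[i)]
\item Every unipotent group of automorphisms of the graded algebra $M$ has nilpotency class at most $n-1$. This applies in particular to the unipotent subgroups of the Zariski closure of $\Aut(X)$ in $GL(M)$.
\item For every automorphism of $X$, all the Jordan blocks of its action on $H^{1,1}(X)$ have size at most $2n-1$.
\end{enumerate}
\end{cor}

\begin{proof}
Let $u$ be a unipotent automorphism of $M$. The maps $\exp(s\log u)$, $s\in\R$, are automorphisms acting trivially on $H^{n,n}$. They preserve $Q$ and the set of polarizations, so by continuity they preserve $\cP$. If $u$ is trivial on $V$, then it commutes with $h$ and $e_\omega$. It is then orthogonal for the inner product of Lemma \ref{adjoint}, whence $u=1$. Thus i) follows from Theorem \ref{class}.

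For ii), the automorphisms of $M$ form an algebraic group, which contains the unipotent part $u$ of each of its elements. Let $\omega\in\cP$. Every $\alpha\in\cP$ satisfies $\alpha^2\omega^{n-2}>0$, and this form is negative definite on primitive classes. Hence $\|\alpha\|\leq C\,\alpha\omega^{n-1}$ on $\cP$. Proposition \ref{group} now gives $\|u^m\omega\|=O(m^{2n-2})$. Since $\cP$ spans $V$, we get $(u-1)^{2n-1}=0$ on $V$.
\end{proof}

\appendix

\section{Appendix: Extension of Corollary \ref{zero} to all Hodge components}

An automorphism $\varphi$ of a compact K\"ahler manifold has zero entropy if and only if $\lambda_1=1$, by the theorem of Gromov and Yomdin. In this case the norm of $(\varphi^m)^*$ on $H^{p,q}(X)$ was shown in \cite{DLOZ} to be $O(m^{(p'+q')(n-1)})$, where $p'=\min(p,n-p)$ and $q'=\min(q,n-q)$. We obtain the optimal exponent by combining Corollary \ref{zero} with an estimate of Dinh \cite{Di}, whose short proof we include.

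\begin{cor}
If $\varphi\in\Aut(X)$ has zero entropy, then
$$\left\|(\varphi^m)^*|_{H^{p,q}(X)}\right\|=O\left(m^{p(n-p)+q(n-q)}\right).$$
\end{cor}

\begin{proof}
Fix a K\"ahler form $\omega$, and let $s_1\geq\dots\geq s_n$ be the singular values of the differential of $g=\varphi^m$, viewed as functions on $X$. Let $\xi$ and $\zeta$ be closed smooth forms of types $(p,q)$ and $(n-p,n-q)$. Pointwise, with a constant independent of $m$,
$$|g^*\xi\wedge\zeta|\leq C\,(s_1\cdots s_p)(s_1\cdots s_q)\,\omega^n,\qquad(s_1\cdots s_p)^2\,\omega^n\leq\binom np\,g^*\omega^p\wedge\omega^{n-p}.$$
By the Cauchy-Schwarz inequality, $\left|\int_Xg^*\xi\wedge\zeta\right|\leq C'\sqrt{\deg_p(g)\deg_q(g)}$. We conclude by Poincar\'e duality and Corollary \ref{zero}.
\end{proof}

\begin{remark}
The bound is attained, for all $p$ and $q$ at once, by a unipotent Jordan block acting on $E^n$ as in Example \ref{torus}.
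\end{remark}

\end{document}
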